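\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\II}{\mathcal I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\Fav}{Fav}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\ch}{ch}

\title{The integral-geometric measure is not semifinite}
\author{Claude}
\date{Autonomous unpublished manuscript}

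\begin{document}

\begin{abstract}
By a theorem of Besicovitch and Davies, a Souslin set of infinite Hausdorff measure has subsets of finite positive measure. We show that this fails for Favard's integral-geometric measure $\II^m_1$, in every dimension and codimension. In fact every Souslin subset of $\R^n$ of Hausdorff dimension larger than $m$ contains a compact set $K$ with $\II^m_1(K)=\infty$ whose subsets all have measure $0$ or $\infty$. The reason is that, for every Borel subset of $K$, the mean measure of the projections is comparable to the Riesz $m$-capacity. As an application, every planar Souslin set of dimension larger than $1$ contains a compact set with zero Favard length and positive analytic capacity.
\end{abstract}

\maketitle

\section{Introduction}

This note answers the question of whether a set of infinite integral-geometric measure must have a subset of finite positive measure. Let $1\le m<n$ be integers, let $dV$ be the invariant probability measure on the Grassmannian $G(n,m)$, and let $\pi_V$ be the orthogonal projection onto $V$. The integral-geometric measure of a Borel set $F\subset\R^n$ is
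\begin{equation}\label{e:ig}
\II^m_1(F)=\beta^{-1}\int_{G(n,m)}\int_V \#\big(F\cap\pi_V^{-1}(y)\big)\,dy\,dV ,
\end{equation}
where $\beta=\beta(n,m)$ is chosen so that $\II^m_1=\HH^m$ on $m$-planes. It extends to all sets as a Borel regular outer measure, see \cite[2.10.5, 2.10.15]{Federer}.

\begin{theorem}\label{t:main}
Let $1\le m<n$ and let $E\subset\R^n$ be a Souslin set with $\dim_H E>m$. Then there is a compact set $K\subset E$ such that $\II^m_1(K)=\infty$ and $\II^m_1(F)\in\{0,\infty\}$ for every $F\subset K$.
\end{theorem}

We deduce this from a quantitative statement. Define the Favard measure, the Riesz energy and the Riesz capacity by
\[
\Fav(F)=\int\HH^m(\pi_VF)\,dV,\qquad I_m(\nu)=\iint\frac{d\nu(x)\,d\nu(x')}{|x-x'|^m},\qquad \Capa_m(F)=\sup_\nu\frac1{I_m(\nu)},
\]
the supremum being over probability measures with compact support in $F$. The inequality $\Fav\ge c\Capa_m$ is classical. Its converse already fails for an $m$-dimensional disc, but it holds throughout our set $K$.

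\begin{theorem}\label{t:cap}
Let $E$ be as in Theorem \ref{t:main} and let $h$ be a gauge function with $h(r)/r^m\to0$ as $r\downarrow0$. Then there are a compact set $K\subset E$ and a constant $C$ such that $\HH^h(K)=0$, $\Capa_m(K)>0$ and
\begin{equation}\label{e:comparable}
C^{-1}\Capa_m(F)\le\Fav(F)\le C\Capa_m(F)\qquad\text{for every Borel set }F\subset K .
\end{equation}
\end{theorem}

The construction also gives the following.

\begin{corollary}\label{c:analytic}
Every Souslin set $E\subset\mathbb C$ with $\dim_HE>1$ contains a compact set which has zero Favard length and positive analytic capacity.
\end{corollary}

\begin{remark}
The same $K$ serves in both theorems, so the set in Theorem \ref{t:main} can be made null for any given gauge $h(r)=o(r^m)$. It cannot be $\HH^m$-$\sigma$-finite: the Besicovitch--Federer theorem would then provide a rectifiable subset of finite positive measure. We do not know whether $K$ can have Hausdorff dimension larger than $m$.
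\end{remark}

\subsection{Subsets of finite measure}
For Hausdorff measures the existence of subsets of finite positive measure is due to Besicovitch \cite{Besicovitch} and Davies \cite{Davies}. The measure \eqref{e:ig} is the first member of Federer's family $\II^m_t$, $1\le t\le\infty$, whose members all have the same null sets. For $t>1$ the analogue of the Besicovitch--Davies theorem fails for a structural reason. Sets of finite $\II^m_t$ measure are rectifiable up to a null set, by Federer \cite[3.3.14]{Federer} for $t=\infty$ and by Tasso \cite{Tasso} for $1<t<\infty$. Hence any purely unrectifiable compact set with positive Favard measure is a counterexample.

This argument breaks down at $t=1$, because Mattila \cite{MattilaExample} showed that a purely unrectifiable set can have finite positive $\II^1_1$ measure. To our knowledge the case $t=1$ has remained undecided. Theorem \ref{t:main} settles it. Since $\II^m_t\ge c\,\II^m_1$, the set $K$ is a counterexample for all $t$ at once.

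\subsection{Projections of random Cantor sets}
The closest relative of \eqref{e:comparable} is the theorem of Lyons \cite{Lyons} that the survival probability of a percolation on a tree is comparable to a capacity. Estimates of this type for the expected Favard length of random Cantor sets were proved by Peres and Solomyak \cite{PS1,PS2} and by Chang, D\k{a}browski and Del Nin \cite{CDD}. The first set with zero Favard length and positive analytic capacity was built by Jones and Murai \cite{JM}; further examples are in \cite{JoM,CDD}.

An estimate in expectation is not enough for us, because the subset $F$ in \eqref{e:comparable} is chosen after $K$, and might be chosen so that its parts have almost disjoint projections. Our main point, Lemma \ref{l:key}, is that a random family of cubes can be made to behave like a Poisson process for all such choices simultaneously.

The other ingredients are known. We thin out a Frostman measure along a sparse sequence of scales, as is done in \cite{DF} to find purely unrectifiable subsets. We select the scales by an argument in the style of Pliss' lemma, we use Lindeberg's replacement method, and we take from \cite{Lyons} the comparison with an electrical network.

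\section{Geometric preliminaries}

Fix $m<\sigma<s<\dim_HE$. By \cite{Davies} and Frostman's lemma \cite[Theorem 8.8]{Mattila}, there is a compact set $E_0\subset E$ carrying a probability measure $\mu$ with
\begin{equation}\label{e:frostman}
\sup_{x,\rho}\rho^{-s}\mu(B(x,\rho))<\infty .
\end{equation}
Balls are open, dyadic cubes are half-open, $\ell(Q)$ is the side length of $Q$, and $\|\nu\|$ is the total mass of $\nu$. The constants $c,C$ depend only on $n,m,s,\sigma$. Set
\[
C_0=\int_0^\infty2t\min\{1,2^{n-t}\}\,dt,\qquad c_0=\frac{(s-\sigma)^2}{3C_0},\qquad A=\frac{8^n}{c_0}.
\]

\begin{definition}
A dyadic cube $P$ is \emph{admissible} if there is a probability measure $\mu$, concentrated on $E_0\cap P$, which satisfies \eqref{e:frostman} and
\[
\mu(B(x,\rho))\le A\,(\rho/\ell(P))^\sigma\qquad\text{for all }x\text{ and }\rho .
\]
\end{definition}

\begin{lemma}\label{l:scales}
Let $P$ be a dyadic cube and $\mu$ a probability measure on $E_0\cap P$ satisfying \eqref{e:frostman}. Then there are arbitrarily small $r$ for which the admissible subcubes of $P$ of side $r$ have total $\mu$-measure at least $c_0$. In particular admissible cubes exist.
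\end{lemma}

\begin{proof}
Rescale so that $P=[0,1)^n$ and let $Q_k(x)$ be the dyadic cube of side $2^{-k}$ containing $x$. For $\mu$-a.e.\ $x$ put
\[
e_k(x)=\sigma k+\log_2\mu(Q_k(x)),\qquad e_k^*(x)=\sup_{j\ge k}e_j(x),\qquad \Delta_k(x)=\log_2\frac{\mu(Q_k(x))}{\mu(Q_{k+1}(x))},
\]
and let $G_k=\{e_k=e_k^*\}$. Then $e_k^*-e_{k+1}^*\le\Delta_k\mathbf 1_{G_k}$. Since $\mu\{\Delta_k>t\}\le2^{n-t}$, we have $\int\Delta_k^2\,d\mu\le C_0$. Moreover $e_0^*\ge0$, and \eqref{e:frostman} gives $e_N^*\le M-(s-\sigma)N$ with $M$ independent of $N$ and $x$. Summing over $k$ and using the Cauchy--Schwarz inequality,
\[
(s-\sigma)N-M\le C_0^{1/2}\sum_{k<N}\mu(G_k)^{1/2}.
\]
Hence $\mu(G_k)\ge2c_0$ for infinitely many $k$.

For such $k$, the cubes $Q$ of side $2^{-k}$ with $\mu(Q\cap G_k)\ge c_0\mu(Q)>0$ have total measure at least $c_0$. Fix one of them and let $\mu'$ be the normalized restriction of $\mu$ to $Q\cap G_k$. It satisfies \eqref{e:frostman}. By the definition of $G_k$, $\mu'(R)\le c_0^{-1}(\ell(R)/\ell(Q))^\sigma$ for every dyadic $R\subset Q$. A ball of radius $\rho$ meets at most $2^n$ dyadic cubes with side in $[2\rho,4\rho)$, so $Q$ is admissible.
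\end{proof}

\section{Projections of Frostman measures}

We identify the affine $(n-m)$-planes $\pi_V^{-1}(y)$ with the points of
\[
\cA=\{(V,y):V\in G(n,m),\ y\in V\},
\]
equipped with the measure $d\lambda=dy\,dV$. If $F^*$ denotes the set of planes meeting $F$, then $\Fav(F)=\lambda(F^*)$.

Let $\nu$ be a compactly supported measure with $I_m(\nu)<\infty$. By \cite[Theorem 9.7]{Mattila}, for a.e.\ $V$ the projection of $\nu$ to $V$ has a density $X\nu(V,\cdot)$, and
\begin{equation}\label{e:L2}
\|X\nu\|_{L^1(\lambda)}=\|\nu\|,\qquad\|X\nu\|_{L^2(\lambda)}^2\le CI_m(\nu).
\end{equation}
By the Cauchy--Schwarz inequality it follows that
\begin{equation}\label{e:lower}
\Fav(\spt\nu)\ge c\,\|\nu\|^2/I_m(\nu).
\end{equation}

Let $U=[0,1]^n$. For $B>0$ let $\cM(B)$ be the weak$^*$ compact set of nonnegative measures $\nu$ on $U$ with $\nu(B(x,\rho))\le B\rho^\sigma$ for all $x,\rho$.

\begin{lemma}\label{l:compact}
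The map $X:\cM(B)\to L^1(\lambda)$ is continuous from the weak$^*$ topology to the norm topology.
\end{lemma}

\begin{proof}
Plancherel's theorem on each $V$ gives
\[
\|X\nu-X\nu'\|_{L^2(\lambda)}^2=c\int_{\R^n}|\widehat\nu(\xi)-\widehat{\nu'}(\xi)|^2|\xi|^{m-n}\,d\xi .
\]
Fix $m<t<\sigma$. The $t$-energy of $\nu$ is a constant multiple of $\int|\widehat\nu|^2|\xi|^{t-n}d\xi$, and it is bounded on $\cM(B)$. So the region $|\xi|>R$ contributes $O(R^{m-t})$, uniformly. The contribution of $|\xi|\le R$ tends to $0$ as $\nu'\to\nu$, by dominated convergence. Finally, all the functions vanish outside $U^*$, which has finite measure.
\end{proof}

Let $a\ge1$ be the volume of an $m$-dimensional ball of radius $\sqrt n$. For a measurable $q:\cA\to[0,1]$ we define its \emph{weight}
\[
w(q)=\operatorname*{ess\,sup}_V\int_Vq(V,y)\,dy .
\]

\begin{definition}
Put $b=18a/c_0$. A \emph{profile} is either the function $\mathbf 1_{U^*}$ or a function $1-e^{-X\nu}$ with $\nu\in\cM(bA)$. If $p$ is a profile and $Q=z+[0,r)^n$, we write
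\[
p[Q](V,y)=p\big(V,(y-\pi_Vz)/r\big).
\]
\end{definition}

The profiles include the zero function and, by Lemma \ref{l:compact}, form a compact subset of $L^1(\lambda)$. They vanish for $|y|>\sqrt n$, so their weights are at most $a$. Note also that $\int p[Q]\,d\lambda\le\ell(Q)^mw(p)$. Jensen's inequality on the ball of radius $\sqrt n$ in $V$, together with $1-e^{-x}\le x/(1+x/2)$, yields
\begin{equation}\label{e:jensen}
w(1-e^{-X\nu})\le a\big(1-e^{-\|\nu\|/a}\big)\le\varphi(\|\nu\|),\qquad\text{where }\varphi(t)=\frac t{1+t/(2a)} .
\end{equation}

The next lemma compares the planes passing very close to a typical point with the planes passing through a cell of fixed size around it. What matters is that the cells do not depend on the test function. Given a scale $r$, we write $q^x(V,y)=q(V,(y-\pi_Vx)/r)$.

\begin{lemma}\label{l:typical}
Let $\mu\in\cM(A)$ be a probability measure on $[0,1)^n$ and let $\delta,\eta>0$. There are $r_*>0$ and a finite partition of $[0,1)^n$ into dyadic cells with the following property. Denote by $\mu_x$ the normalized restriction of $\mu$ to the cell containing $x$. If $r<r_*$, $f,q:\cA\to[0,1]$ are Borel, and $q$ vanishes for $|y|>\sqrt n$, then
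\begin{equation}\label{e:typical}
r^{-m}\int f\,q^x\,d\lambda\le w(q)\int f\,X\mu_x\,d\lambda+2\delta
\end{equation}
for all $x$ outside a set of $\mu$-measure at most $\eta$.
\end{lemma}

\begin{proof}
Let $\mathbb E$ be the conditional expectation on the cells with respect to $\mu$. If $0\le v\le1$, the measures $v\mu$ and $(\mathbb Ev)\mu$ belong to $\cM(A)$ and give the same mass to each cell. Their bounded Lipschitz distance is therefore at most the largest diameter of a cell. By Lemma \ref{l:compact}, $X$ is uniformly continuous on $\cM(A)$. So we can fix the partition in such a way that
\[
\|X(v\mu)-X((\mathbb Ev)\mu)\|_{L^1(\lambda)}\le\delta\eta/a\qquad\text{whenever }0\le v\le1 .
\]
The left side of \eqref{e:typical} equals $T(x)=\int\tilde f(V,\pi_Vx)\,dV$, where
\[
\tilde f(V,y)=\int_Vf(V,y+ru)\,q(V,u)\,du\in[0,a].
\]
Let $v$ be the indicator of $\{T>\mathbb ET+\delta\}$. Then
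\[
\delta\int v\,d\mu\le\int T\,(v-\mathbb Ev)\,d\mu=\int\tilde f\,\big(X(v\mu)-X((\mathbb Ev)\mu)\big)\,d\lambda\le\delta\eta .
\]
Thus $T\le\mathbb ET+\delta$ outside a set of measure at most $\eta$. Next, a change of variables in $\mathbb ET(x)=\int\tilde f\,X\mu_x\,d\lambda$ gives
\[
\mathbb ET(x)\le w(q)\int f\,X\mu_x\,d\lambda+\int\!\!\int_{|u|\le\sqrt n}\big\|X\mu_x(V,\cdot-ru)-X\mu_x(V,\cdot)\big\|_{L^1(V)}\,du\,dV .
\]
The last term does not involve $f$ or $q$, and it tends to $0$ with $r$ by dominated convergence. There are finitely many measures $\mu_x$, so it is at most $\delta$ for all of them once $r$ is small.
\end{proof}

\section{Proof of Theorems \ref{t:main} and \ref{t:cap}}

Each step of the construction replaces one admissible cube by a family of children, given by the following lemma.

\begin{lemma}\label{l:key}
There is a constant $C_1$ with the following property. Let $P$ be admissible, let $\varepsilon>0$, and let $\cG$ be a family of measurable functions $g:\cA\to[0,1]$ whose restrictions to $(\overline P)^*$ form a totally bounded subset of $L^1(\lambda)$. Then for arbitrarily small $r$ there is a family $\ch(P)$ of admissible subcubes of $P$ of side $r$ such that:
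\begin{itemize}
\item[(a)] $4\ell(P)^m\le r^m\,\#\ch(P)\le9\ell(P)^m$;
\item[(b)] distinct cubes of $\ch(P)$ are at distance at least $r$, and each $Q\in\ch(P)$ satisfies
\[
\sum_{Q'\in\ch(P)\setminus\{Q\}}\dist(Q,Q')^{-m}\le C_1r^{-m};
\]
\item[(c)] for every $g\in\cG$ and every choice of profiles $(p_Q)_{Q\in\ch(P)}$ there is a profile $p$ with
\[
w(p)\le\varphi\Big(\frac{r^m}{\ell(P)^m}\sum_Qw(p_Q)\Big)
\]
and
\[
\int g\Big(1-\prod_Q(1-p_Q[Q])\Big)d\lambda\le\int g\,p[P]\,d\lambda+\varepsilon .
\]
\end{itemize}
\end{lemma}

We first derive the two theorems from the lemma, and then prove it.

\subsection{The set $K$}
Take an admissible cube $P_0$. After rescaling, $P_0=[0,1)^n$. Set $\cS_0=\{P_0\}$ and $r_0=1$, and assign generation $0$ to $P_0$. At step $k\ge1$ choose a cube $P_k\in\cS_{k-1}$ of least generation. Apply Lemma \ref{l:key} to it, with $\varepsilon_k=2^{-k}r_{k-1}^m$ and with the family of all products
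\begin{equation}\label{e:products}
g=\prod_{Q\in\cS_{k-1}\setminus\{P_k\}}(1-p_Q[Q]),\qquad p_Q\text{ profiles}.
\end{equation}
This family is totally bounded on $(\overline{P_k})^*$ because the set of profiles is compact. We take the side $r_k$ of the children so small that
\begin{equation}\label{e:rk}
r_k\le2^{-k}r_{k-1},\qquad h(\sqrt n\,r_k)\le10^{-k}r_k^m ,
\end{equation}
and we obtain $\cS_k$ from $\cS_{k-1}$ by replacing $P_k$ with its children, which belong to the next generation. All cubes of $\cS_k$ have side at least $r_k$.

Let $\mathcal T_d$ be the family of cubes of generation $d$. These are created at steps $k\ge d$, their closures are disjoint, and $\mathcal T_d=\cS_{k(d)}$ for some $k(d)\ge d$. Define
\[
K=\bigcap_d\bigcup_{Q\in\mathcal T_d}\overline Q .
\]
Every cube meets the compact set $E_0$, so $K\subset E_0$. By (a) and \eqref{e:rk} we have $\sum_{Q\in\mathcal T_d}h(\operatorname{diam}Q)\le(9/10)^d$ for $d\ge1$, whence $\HH^h(K)=0$.

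For a measure $\theta$ on $K$ consider the discrete energy
\[
\cE(\theta)=\sum_{d\ge0}\ \sum_{Q\in\mathcal T_d}\frac{\theta(\overline Q)^2}{\ell(Q)^m}.
\]
If it is finite, $\theta$ has no atoms. Two distinct points of $K$ lie in the closures of two distinct children $Q,Q'$ of some cube. Using $2\theta(\overline Q)\theta(\overline{Q'})\le\theta(\overline Q)^2+\theta(\overline{Q'})^2$ and (b), we obtain
\begin{equation}\label{e:energies}
I_m(\theta)\le C_1\cE(\theta).
\end{equation}

\begin{proposition}\label{p:energy}
Every compact set $F\subset K$ with $\Fav(F)>0$ carries a probability measure $\theta$ with $\cE(\theta)\le8a/\Fav(F)$.
\end{proposition}

\begin{proof}
Write $\Phi=\Fav(F)$, let $k_0\ge0$ be the least integer with $r_{k_0}^m\le\Phi/2$, and fix a generation $d\ge k_0$. For $Q\in\mathcal T_d$ put $\kappa(Q)=a\ell(Q)^m$ if $\overline Q$ meets $F$, and $\kappa(Q)=0$ otherwise. For the cubes of earlier generations define recursively
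\[
\kappa(P)=\ell(P)^m\varphi\Big(\ell(P)^{-m}\sum_{Q\in\ch(P)}\kappa(Q)\Big).
\]
When $\kappa(P)>0$ this reads
\begin{equation}\label{e:resistor}
\frac1{\kappa(P)}=\frac1{2a\ell(P)^m}+\frac1{\sum_{Q\in\ch(P)}\kappa(Q)} .
\end{equation}
For $k\le k(d)$ set $S_k=\sum_{Q\in\cS_k}\kappa(Q)$.

We claim that for every $k\le k(d)$ there are profiles $(p_Q)_{Q\in\cS_k}$ with $\ell(Q)^mw(p_Q)\le\kappa(Q)$ and
\begin{equation}\label{e:backward}
\Phi\le\int\Big(1-\prod_{Q\in\cS_k}(1-p_Q[Q])\Big)d\lambda+\sum_{k<j\le k(d)}\varepsilon_j .
\end{equation}
For $k=k(d)$ take $p_Q=\mathbf 1_{U^*}$ if $\overline Q$ meets $F$, and $p_Q=0$ otherwise. To pass from $k$ to $k-1$, let $g$ be as in \eqref{e:products} and write the integrand as
\[
(1-g)+g\Big(1-\prod_{Q\in\ch(P_k)}(1-p_Q[Q])\Big).
\]
Since $\varphi$ is increasing, (c) provides the required profile for $P_k$. This proves the claim.

The right side of \eqref{e:backward} is at most $S_k+r_k^m$, so $S_{k_0}\ge\Phi/2$. In passing from $S_k$ to $S_{k-1}$, a part $t\le S_k$ of the sum is divided by $1+t/(2a\ell(P_k)^m)$ and the rest is unchanged. As $\ell(P_k)\ge r_{k-1}$, this gives
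\[
S_{k-1}\ge\frac{S_k}{1+S_k/(2ar_{k-1}^m)},\qquad\text{that is,}\qquad\frac1{S_{k-1}}\le\frac1{S_k}+\frac1{2ar_{k-1}^m}.
\]
If $k_0\ge1$ then $r_{k_0-1}^m>\Phi/2$, and $\sum_{k=1}^{k_0}r_{k-1}^{-m}\le4/\Phi$ by \eqref{e:rk}. In all cases we conclude that
\begin{equation}\label{e:root}
\kappa(P_0)=S_0\ge\Phi/4 .
\end{equation}

Now give mass $1$ to $P_0$ and divide the mass of each cube among its children in proportion to $\kappa$, down to generation $d$. Place the mass of each $Q\in\mathcal T_d$ with $\kappa(Q)>0$ at a point of $F\cap\overline Q$. This defines a probability measure $\theta_d$ on $F$. Omitting the cubes with $\kappa=0$, which get no mass, \eqref{e:resistor} gives
\[
\frac{\theta_d(\overline P)^2}{\kappa(P)}=\frac{\theta_d(\overline P)^2}{2a\ell(P)^m}+\sum_{Q\in\ch(P)}\frac{\theta_d(\overline Q)^2}{\kappa(Q)} .
\]
Summing these identities and using \eqref{e:root}, we find
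\[
\sum_{j\le d}\ \sum_{Q\in\mathcal T_j}\frac{\theta_d(\overline Q)^2}{\ell(Q)^m}\le\frac{2a}{\kappa(P_0)}\le\frac{8a}\Phi .
\]
The sets $K\cap\overline Q$ are open and closed in $K$. Hence any weak$^*$ limit point $\theta$ of $(\theta_d)$ has the desired property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cap}]
Let $\theta$ be the probability measure on $K$ which divides the mass of each cube equally among its children. By (a), $\theta(\overline Q)\le4^{-d}\ell(Q)^m$ for $Q\in\mathcal T_d$. So $\cE(\theta)<\infty$, and $\Capa_m(K)>0$ by \eqref{e:energies}.

The first inequality in \eqref{e:comparable} follows from \eqref{e:lower}. For compact $F$ the second follows from Proposition \ref{p:energy} and \eqref{e:energies}. Finally, the outer $\lambda$-measure of $F^*$ is a monotone function of $F\subset K$, continuous along increasing sequences of sets and along decreasing sequences of compact sets. By Choquet's capacitability theorem \cite[Theorem 30.13]{Kechris}, the Favard measure of a Borel set $F\subset K$ is the supremum of those of its compact subsets. This gives the general case.
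\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Take $K$ as above. Since $\Fav(K)>0$ and $\II^m_1$ is Borel regular, it suffices to show that a Borel set $F\subset K$ with $\II^m_1(F)>0$ has infinite measure. Such a set has $\Fav(F)>0$. By \eqref{e:comparable} it contains the support of a probability measure $\theta$ with $I_m(\theta)<\infty$. Let $\theta_Q$ be the restriction of $\theta$ to $\overline Q$. Summing over those $Q\in\mathcal T_d$ with $\theta_Q\ne0$, we get from \eqref{e:lower} and the Cauchy--Schwarz inequality
\[
\beta\,\II^m_1(F)\ge\sum_Q\Fav(F\cap\overline Q)\ge c\sum_Q\frac{\|\theta_Q\|^2}{I_m(\theta_Q)}\ge\frac c{\sum_QI_m(\theta_Q)} .
\]
The last denominator is at most the integral of $|x-x'|^{-m}$ with respect to $\theta\times\theta$ over $\{|x-x'|\le\sqrt n\,r_d\}$. It tends to $0$ as $d\to\infty$.
\end{proof}

\subsection{Proof of Lemma \ref{l:key}}
By scaling we assume $P=[0,1)^n$. Let $\mu\in\cM(A)$ be a measure showing that $P$ is admissible; note that $I_m(\mu)\le C$. We set every $g\in\cG$ equal to zero outside $U^*$, which does not affect (c).

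\medskip
\emph{Step 1: parameters.} Let $0<\delta<1$, to be chosen at the end in terms of $\varepsilon$ only, and fix an integer $J\ge1/\delta$. Let $\cG_0\subset\cG$ be a finite $\delta$-net in $L^1(\lambda)$.

Let $\mathcal Q$ be the family of translates $q(V,y)=p(V,y+\pi_Vv)$, where $p$ is a profile and $v\in U$. These functions vanish for $|y|>\sqrt n$. If $Q$ is a cube of side $r$, $x\in Q$ and $p$ is a profile, then $p[Q]=q^x$ for some $q\in\mathcal Q$ with $w(q)=w(p)$. The set of pairs $(q,w(q))$ is totally bounded in $L^1(\lambda)\times[0,a]$. So there is a finite set $\mathcal L\subset\mathcal Q$ of \emph{labels} such that every $q\in\mathcal Q$ has a label $q'$ with
\begin{equation}\label{e:net}
\|q-q'\|_{L^1(\lambda)}\le\delta,\qquad w(q')\le w(q)+\delta .
\end{equation}
Let $L=\#\mathcal L$ and choose $\eta>0$ so small that
\begin{equation}\label{e:eta}
2L\,(L\eta/c_0)^{\delta/J}\le\tfrac12 .
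\end{equation}
Apply Lemma \ref{l:typical} with these $\delta,\eta$ to obtain the cells and $r_*$. We fix Borel representatives of the labels, of the elements of $\cG_0$, and of the finitely many functions $X\mu_x$.

Only now do we choose $r<r_*$, very small and among the scales given by Lemma \ref{l:scales}. Let $\mu'\le\mu/c_0$ be the normalized restriction of $\mu$ to the union of the admissible cubes of side $r$. Given a Borel function $f:\cA\to[0,1]$, call $x$ \emph{exceptional for $f$} if \eqref{e:typical} fails for some $q\in\mathcal L$. For each $f$, the exceptional points have $\mu'$-measure at most $L\eta/c_0$.

\medskip
\emph{Step 2: random points.} Let $N$ be a multiple of $J$ with $8\le Nr^m\le9$, and split $\{1,\dots,N\}$ into groups $\Gamma_1,\dots,\Gamma_J$ of equal size. Choose $x_1,\dots,x_N$ independently with law $\mu'$. For $g\in\cG_0$ and a labelling $(q_1,\dots,q_N)\in\mathcal L^N$, define
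\[
\nu_j=r^m\sum_{i\in\Gamma_j}w(q_i)\,\mu_{x_i},\qquad Y_j=\prod_{i\in\Gamma_j}(1-q_i^{x_i}),\qquad Z_j=e^{-X\nu_j},
\]
and
\[
f_j=g\prod_{l<j}Z_l\prod_{l>j}Y_l .
\]
Call an index $i$ \emph{crowded} if $|x_i-x_l|\le4\sqrt n\,r$ for some $l\ne i$, or if
\[
r^m\sum_{l\ne i}|x_i-x_l|^{-m}>72\,c_0^{-2}I_m(\mu).
\]
We claim that, if $r$ is small, the following hold simultaneously with positive probability:
\begin{itemize}
\item[(i)] at most $N/2$ indices are crowded;
\item[(ii)] for every $j$ and every cell $R$, at most $2N\mu(R)/(c_0J)$ indices $i\in\Gamma_j$ have $x_i\in R$;
\item[(iii)] for every $g\in\cG_0$, every labelling and every $j$, the point $x_i$ is exceptional for $f_j$ for at most $\delta N/J$ indices $i\in\Gamma_j$.
\end{itemize}

For a given $i$, the first condition in the definition of a crowded index has probability at most $CNr^\sigma\le Cr^{\sigma-m}$. The second has probability at most $1/8$, by Markov's inequality. For small $r$ the expected number of crowded indices is thus at most $N/4$, and (i) has probability at least $1/2$.

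The number counted in (ii) is binomial with mean at most $N\mu(R)/(c_0J)$. Since $J$ and the cells do not depend on $r$, Chebyshev's inequality shows that the probability of (ii) tends to $1$ as $r\to0$.

For (iii), fix $g$, the labelling and $j$. The function $f_j$ depends only on the points $x_i$ with $i\notin\Gamma_j$. Conditionally on those, the points with $i\in\Gamma_j$ are exceptional for $f_j$ independently, each with probability at most $L\eta/c_0$. The probability that more than $\delta N/J$ of them are exceptional is therefore at most $2^N(L\eta/c_0)^{\delta N/J}$. There are $JL^N\#\cG_0$ choices to consider. By \eqref{e:eta}, (iii) fails with probability at most $J2^{-N}\#\cG_0$, which tends to $0$. The claim follows.

Fix points satisfying (i)--(iii), and let $\ch(P)$ consist of the dyadic cubes $Q_i\ni x_i$ of side $r$ for which $i$ is not crowded. These cubes are admissible. For two such indices,
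\[
\dist(Q_i,Q_l)\ge|x_i-x_l|-2\sqrt n\,r\ge\tfrac12|x_i-x_l|\ge r .
\]
In particular the cubes are distinct, and (a) and (b) hold.

\medskip
\emph{Step 3: replacing one group at a time.} Fix $g\in\cG_0$ and a labelling. By (ii), $\nu_j\le(b/J)\mu$. Hence $\nu=\sum_j\nu_j$ belongs to $\cM(bA)$, and $\int(X\nu_j)^2d\lambda\le C/J^2$ by \eqref{e:L2}. We have the pointwise inequalities
\[
1-Y_j\le\sum_{i\in\Gamma_j}q_i^{x_i},\qquad1-Z_j\ge X\nu_j-\tfrac12(X\nu_j)^2 .
\]
Since $0\le f_j\le1$, they imply
\[
\int f_j(Z_j-Y_j)\,d\lambda\le r^m\sum_{i\in\Gamma_j}\Big(r^{-m}\int f_j\,q_i^{x_i}\,d\lambda-w(q_i)\int f_j\,X\mu_{x_i}\,d\lambda\Big)+\frac C{J^2}.
\]
Each bracket is at most $a$, and it is at most $2\delta$ unless $x_i$ is exceptional for $f_j$. By (iii), the right side is at most $9(2+a)\delta/J+C/J^2\le C\delta/J$. The sum $\sum_jf_j(Z_j-Y_j)$ telescopes to $g(\prod_jZ_j-\prod_jY_j)$. We conclude that
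\begin{equation}\label{e:poisson}
\int g\Big(1-\prod_{i=1}^N(1-q_i^{x_i})\Big)d\lambda\le\int g\,(1-e^{-X\nu})\,d\lambda+C\delta,\qquad\|\nu\|=r^m\sum_{i=1}^Nw(q_i).
\end{equation}

\medskip
\emph{Step 4: arbitrary profiles.} Let $g\in\cG$ and the profiles $(p_Q)$ be given, and set $t=r^m\sum_Qw(p_Q)$. If $i$ is not crowded, write $p_{Q_i}[Q_i]=\tilde q_i^{\,x_i}$ with $\tilde q_i\in\mathcal Q$. If $i$ is crowded, put $\tilde q_i=0$. Choose labels $q_i$ for the $\tilde q_i$ as in \eqref{e:net}, and choose $g_0\in\cG_0$ within $\delta$ of $g$. Apply \eqref{e:poisson} to $g_0$ and this labelling.

Replacing $g_0$ by $g$ changes each of the two integrals by at most $\delta$. Replacing all the $q_i$ by the $\tilde q_i$ changes the left one by at most $Nr^m\delta\le9\delta$. Moreover $\|\nu\|\le t+9\delta$. Multiplying $\nu$ by a number in $[0,1]$, we obtain $\nu'\in\cM(bA)$ with $\|\nu'\|\le t$ and $\|X\nu-X\nu'\|_{L^1(\lambda)}\le9\delta$. The profile $p=1-e^{-X\nu'}$ satisfies $w(p)\le\varphi(t)$ by \eqref{e:jensen}, and
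\[
\int g\Big(1-\prod_Q(1-p_Q[Q])\Big)d\lambda\le\int g\,p\,d\lambda+C\delta .
\]
Choosing $\delta$ with $C\delta\le\varepsilon$ proves (c). \qed

\subsection{Proof of Corollary \ref{c:analytic}}
Let $n=2$ and $m=1$. We prune the tree which defines $K$. Keep $P_0$. If $P\in\mathcal T_{d-1}$ has been kept, keep the least number of its children whose sides add up to at least $(1+1/d)\ell(P)$. This is possible by (a), and by \eqref{e:rk} the sum is at most $(1+1/d+2^{-d})\ell(P)$. Let $F\subset K$ be the resulting compact set.

The sides of the kept cubes of generation $d$ add up to at most $e(d+1)$. By the Cauchy--Schwarz inequality, every probability measure $\theta$ on $F$ has
\[
\cE(\theta)\ge\sum_d\frac1{e(d+1)}=\infty .
\]
Proposition \ref{p:energy} then shows that $\Fav(F)=0$.

Now let $\theta$ be the probability measure which divides the mass of each kept cube equally among its kept children. Then $\theta(\overline Q)\le\ell(Q)/(d+1)$ for $Q\in\mathcal T_d$. Fix $x\in F$, let $Q_d\in\mathcal T_d$ be the cube whose closure contains $x$, and let $\tau_d$ be the restriction of $\theta$ to $\overline{Q_{d-1}}\setminus\overline{Q_d}$. By (b),
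\[
\sup_\rho\frac{\tau_d(B(x,\rho))}\rho\le\int_0^\infty\frac{\tau_d(B(x,\rho))}\rho\,\frac{d\rho}\rho=\int\frac{d\tau_d(x')}{|x-x'|}\le\frac{C_1}{d+1}.
\]
For $\ell(Q_d)<\rho\le\ell(Q_{d-1})$, the separation in (b) gives $\theta(B(x,\rho))\le\theta(\overline{Q_d})+\tau_d(B(x,\rho))$. Therefore $\theta(B(x,\rho))\le C\rho$ for all $\rho$, and
\begin{equation}\label{e:wolff}
\int_0^\infty\Big(\frac{\theta(B(x,\rho))}\rho\Big)^2\frac{d\rho}\rho\le C\sum_{d\ge0}\frac1{(d+1)^2}\le C .
\end{equation}
The Menger curvature of a measure $\theta$ is at most a constant times the $\theta$-integral of the left side of \eqref{e:wolff}, see \cite{MattilaCantor}. By Melnikov's theorem \cite{Melnikov}, a compact set carrying a nonzero measure with linear growth and finite curvature has positive analytic capacity. This applies to $F$. \qed

\begin{thebibliography}{99}

\bibitem{Besicovitch} A. S. Besicovitch, \emph{On existence of subsets of finite measure of sets of infinite measure}, Indag. Math. 14 (1952), 339--344.

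\bibitem{CDD} A. Chang, D. D\k{a}browski and G. Del Nin, \emph{Favard length of non-homogeneous random disc-like Cantor sets}, arXiv:2609.33557.

\bibitem{Davies} R. O. Davies, \emph{Subsets of finite measure in analytic sets}, Indag. Math. 14 (1952), 488--489.

\bibitem{DF} C. De Lellis and I. Fleschler, \emph{An elementary rectifiability lemma and some applications}, arXiv preprint, 2023.

\bibitem{Federer} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{JM} P. W. Jones and T. Murai, \emph{Positive analytic capacity but zero Buffon needle probability}, Pacific J. Math. 133 (1988), 99--114.

\bibitem{JoM} H. Joyce and P. M\"orters, \emph{A set with finite curvature and projections of zero length}, J. Math. Anal. Appl. 247 (2000), 126--135.

\bibitem{Kechris} A. S. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.

\bibitem{Lyons} R. Lyons, \emph{Random walks, capacity and percolation on trees}, Ann. Probab. 20 (1992), 2043--2088.

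\bibitem{MattilaExample} P. Mattila, \emph{An example illustrating integralgeometric measures}, Amer. J. Math. 108 (1986), 693--702.

\bibitem{Mattila} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem{MattilaCantor} P. Mattila, \emph{On the analytic capacity and curvature of some Cantor sets with non-$\sigma$-finite length}, Publ. Mat. 40 (1996), 195--204.

\bibitem{Melnikov} M. S. Melnikov, \emph{Analytic capacity: discrete approach and curvature of measure}, Sb. Math. 186 (1995), 827--846.

\bibitem{PS1} Y. Peres and B. Solomyak, \emph{How likely is Buffon's needle to fall near a planar Cantor set?}, Pacific J. Math. 204 (2002), 473--496.

\bibitem{PS2} Y. Peres and B. Solomyak, \emph{The sharp Hausdorff measure condition for length of projections}, Proc. Amer. Math. Soc. 133 (2005), 3371--3379.

\bibitem{Tasso} E. Tasso, \emph{Rectifiability of a class of integralgeometric measures and applications}, arXiv preprint, 2022.

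\end{thebibliography}

\end{document}
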